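# Sharp decay and modified scattering for large solutions of non-integrable defocusing Schrödinger equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the one-dimensional defocusing cubic–quintic Schrödinger equation with finite energy and variance decays like $t^{-1/2}$ and exhibits modified scattering. Neither the data nor the quintic coupling is assumed small. The same holds for every smooth defocusing nonlinearity with a nonzero cubic term. The proof controls a scattering matrix in $SU(1,1)$ on each ray, and its last step is a reduction to an ODE along rays, as in Alazard–Delort.

## 1. Introduction

Consider

$$iu_t+u_{xx}=g(|u|^2)u,\qquad u(0)=u_0\in\Sigma:=\{f\in H^1(\mathbb R):xf\in L^2\}.\tag{1.1}$$

The model case is $g(|u|^2)u=2|u|^2u+\mu|u|^pu$ with $\mu\ge0$. The cubic term is long-range, so one expects linear decay with a logarithmic phase correction.

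### Previous results

- **Small data.** Modified scattering was proved by Hayashi and Naumkin [HN]. Other proofs are in [LS, KP, IT].
- **The integrable case $\mu=0$.** Deift and Zhou [DZ2] treated all data in $\Sigma$, with remainder $O(t^{-3/4+\varepsilon})$. The remainder was sharpened in [DM].
- **Nearly integrable equations.** Deift and Zhou [DZ1] treated $\mu>0$ sufficiently small, depending on the data. See [CLT] for spatially localized perturbations.
- **Large data without integrability.** Cazenave and Naumkin [CN] treated a class of nonvanishing, highly oscillating data. Georgiev and Ozawa [GO] proved a completeness result that assumes the sharp decay. Solutions with large prescribed final states were constructed by Kawamoto and Mizutani [KM] and by Shen and Wu [SW].

To my knowledge, sharp decay for all data in $\Sigma$ was not known for any non-integrable equation (1.1) with a cubic term. The pseudoconformal law gives only $t^{-1/3}$ (see [GO] and Lemma 1).

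### The new result

Let $g(\rho)=2\rho+h(\rho)$ with $h\in C^2(0,\infty)$ real, and let $G(\rho)=\int_0^\rho g$. Assume:

- **(H1)** For some $p>19/6$, $|h^{(j)}(\rho)|\le C\rho^{p/2-j}$ for $0<\rho\le1$ and $j=0,1,2$.
- **(H2)** $\rho g(\rho)>G(\rho)$ for all $\rho>0$.

**Theorem.** *Let $u_0\in\Sigma$ be arbitrary. For $t\ge1$ and every $\varepsilon>0$, the solution of (1.1) satisfies*

$$\|u(t)\|_{L^\infty}\le Ct^{-1/2},\qquad \|(x+2it\partial_x)u(t)\|_{L^2}\le C_\varepsilon t^\varepsilon.$$

*There is $W\in\bigcap_{\sigma<1}H^\sigma(\mathbb R)$, with $\|W\|_{L^2}=\|u_0\|_{L^2}$, such that*

$$u(t,x)=\frac1{\sqrt t}\,W\Big(\frac xt\Big)\exp\Big(\frac{ix^2}{4t}-2i\Big|W\Big(\frac xt\Big)\Big|^2\log t\Big)+\mathrm{err}(t,x),$$

$$\|\mathrm{err}(t)\|_{L^\infty}\le C_\varepsilon t^{-3/4+\varepsilon},\qquad\|\mathrm{err}(t)\|_{L^2}\le C_\varepsilon t^{-1/2+\varepsilon}.$$

*The constants are uniform on bounded subsets of $\Sigma$.*

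The theorem covers the model case for every $\mu\ge0$ and $p>19/6$, in particular the cubic–quintic equation. After multiplying $u$ by a constant, it covers every smooth nondecreasing $g$ with $g(0)=0<g'(0)$, such as $\rho/(1+\rho)$. Negative times follow by time reversal. The range $2<p\le19/6$ is not covered.

### The method

In their work on water waves, Alazard and Delort [AD] proceed in three steps.

1. Vector field estimates, which are allowed to grow, show that the solution is a semiclassical Lagrangian distribution.
2. Ellipticity and normal forms dispose of the region away from the Lagrangian.
3. What remains is an ODE along each ray $x=ty$, which yields the uniform bound.

For large data the vector field norms may a priori grow so fast that the remainder in this ODE is not integrable. We work with a different amplitude: the Zakharov–Shabat scattering matrix at the frequency that the Lagrangian $\{\xi=x/2t\}$ attaches to the ray. It satisfies a differential inequality of Osgood type, so it stays bounded whatever its initial size (§5). We recover pointwise control of $u$ from it (§6). The usual ODE then applies (§7).

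The evolution equation for scattering data under a perturbation is classical [K, DZ1]. The construction of energies from the transmission coefficient in §4 follows an idea of [KVZ, KT]. The energy for the linearized equation in §7 is a variant of the one in [KM].

## 2. Ray variables and the first energy

By (H2), $G(\rho)/\rho$ is increasing, so $G>0$. Hence $u\in C(\mathbb R;\Sigma)$ is global and bounded in $H^1$ [C]. Implicit constants depend only on $g$ and on a bound for $\|u_0\|_\Sigma$. It suffices to consider $t\ge t_0$, where $t_0$ is large in terms of the same quantities.

Write

$$u=t^{-1/2}e^{ix^2/4t}v(t,y),\qquad y=x/t,\qquad\hbar=t^{-1/2},\qquad z=y/\hbar,\qquad V(t,z)=v(t,\hbar z).$$

**Conventions.** A prime denotes $\partial_z$. A dot denotes $t\partial_t$ *at fixed $y$*, so that $(f')^{\cdot}=(\dot f)'-\frac12f'$. Convolutions and the norms $\|\cdot\|_r$ refer to $z$. We put $A=1+\|V\|_\infty$. We fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$, and set $\chi_\kappa(z)=\kappa\chi(\kappa z)$.

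Equation (1.1) becomes

$$i\dot V+V''=2|V|^2V+\mathcal F(V),\qquad\mathcal F(V)=t\,h(|V|^2/t)V,\tag{2.1}$$

and for $|V|\lesssim\sqrt t$ we have

$$|D^j\mathcal F(V)|\lesssim t^{1-p/2}|V|^{p+1-j},\qquad j=0,1,2.\tag{2.2}$$

The identities for time derivatives in §§2–4 are justified by approximation. Replace $u$ by $u_m=e^{it\partial_x^2}\Pi_me^{-it\partial_x^2}u$, where $\Pi_m$ projects onto the first $m$ Hermite functions. Then $u_m$ is Schwartz in $x$, and both $u_m$ and $(i\partial_t+\partial_x^2)u_m$ converge in $C_{\rm loc}(\mathbb R;\Sigma)$.

**Lemma 1.** $\|V\|_2^2+\|V'\|_2^2+\|V\|_4^4\lesssim t^{1/2}$ *and* $A\lesssim t^{1/6}$.

*Proof.* Let $\rho=|v|^2/t$ and $H=\int\big(t^{-2}|v_y|^2+tG(\rho)\big)dy$. The pseudoconformal law is

$$\dot H=-\int\big(2t^{-2}|v_y|^2+t(\rho g-G)\big)dy.$$

Since $\rho$ is bounded, $G\asymp\rho^2\asymp\rho g-G$. Thus $H\lesssim t^{-c}$ for some $c>0$. The inequality $\|v\|_{L^\infty}^3\lesssim\int|v|^2|v_y|\,dy$ gives $\|u\|_{L^\infty}^3\lesssim H$.

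By (H1), $\rho g-G=(1+O(\rho^{p/2-1}))G$. Therefore $\dot H\le-(1-Ct^{-c'})H$ for some $c'>0$, and $H\lesssim t^{-1}$. Together with conservation of mass, this proves the lemma. ∎

Hypothesis (H2) is not used again.

## 3. The Zakharov–Shabat system

Let $\sigma_1,\sigma_3$ be the Pauli matrices, and let $|\cdot|$ denote the operator norm on matrices. For $q\in L^1\cap L^\infty$ and $\zeta=k+i\kappa$ with $\kappa\ge0$, consider

$$f'=\big(-i\zeta\sigma_3+\mathsf N(q)\big)f,\qquad\mathsf N(q)=\begin{pmatrix}0&q\\\bar q&0\end{pmatrix}.$$

We use the following classical facts [FT, Part One, Ch. I].

- There are solutions $\phi,\psi$ with $e^{i\zeta z}\phi\to(1,0)^T$ as $z\to-\infty$ and $e^{-i\zeta z}\psi\to(0,1)^T$ as $z\to+\infty$. Put $a(\zeta)=\det(\phi,\psi)$.
- The functions $e^{i\zeta z}\phi$, $e^{-i\zeta z}\psi$ and $a$ are bounded and continuous for $\kappa\ge0$, and analytic for $\kappa>0$. As $|\zeta|\to\infty$ they tend to $(1,0)^T$, $(0,1)^T$ and $1$.
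- For $\kappa>0$, $e^{i\zeta z}\phi\to(a,0)^T$ as $z\to+\infty$, and $e^{-i\zeta z}\psi\to(0,a)^T$ as $z\to-\infty$.
- For real $\zeta=k$, let $\Phi,\Psi$ be the matrix solutions asymptotic to $e^{-ikz\sigma_3}$ at $-\infty$ and $+\infty$ respectively. They lie in $SU(1,1)$, with $\phi$ the first column of $\Phi$ and $\psi$ the second column of $\Psi$. Put $S=\Psi^{-1}\Phi=\begin{pmatrix}a&\bar b\\b&\bar a\end{pmatrix}$ and $r=b/a$. Then
$$|S|\le e^{\|q\|_1},\qquad\int|r|^2dk\le\int\log|a|^2dk=\pi\|q\|_2^2.\tag{3.1}$$

Recall that $T\in SU(1,1)$ satisfies $1\le|T_{11}|=|T_{22}|\le|T|=|T^{-1}|\le2|T_{11}|$.

Variation of constants gives the derivative of $S$ with respect to $q\in L^1$:

$$\delta S=\int\Psi^{-1}\mathsf N(\delta q)\Phi\,dz.\tag{3.2}$$

If $iu_t+u_{xx}-2|u|^2u=f$, the scattering matrix of $u(t)$ satisfies

$$\partial_tS+2ik^2[\sigma_3,S]=\int\Psi^{-1}\mathsf N(-if)\Phi\,dx.\tag{3.3}$$

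To see this, let $B=-i(2k^2+|u|^2)\sigma_3+2k\mathsf N(u)+i\sigma_3\mathsf N(u_x)$. The integrand in (3.3) is the $x$-derivative of $\Psi^{-1}(\Phi_t-B\Phi)$. This matrix tends to $S_t+2ik^2\sigma_3S$ at $+\infty$ and to $2ik^2S\sigma_3$ at $-\infty$. In particular, the cubic flow conserves $a$.

Put $s=\phi_2/\phi_1$ and $s_+=\psi_1/\psi_2$. We have $(|\phi_1|^2-|\phi_2|^2)'=2\kappa|\phi|^2$, so $|s|<1$. Integrating the logarithmic derivative of $e^{-2\kappa z}(|\phi_1|^2-|\phi_2|^2)$, and arguing symmetrically for $\psi$, gives

$$\log|a(\zeta)|=2\kappa\int\frac{|s|^2}{1-|s|^2}\,dz=2\kappa\int\frac{|s_+|^2}{1-|s_+|^2}\,dz\qquad(\kappa>0).\tag{3.4}$$

Thus $\log|a|$ is a bounded nonnegative harmonic function. We also have

$$s'=2i\zeta s+\bar q-qs^2,\qquad|s|,|s_+|\le\frac{\|q\|_\infty}{2\kappa}.\tag{3.5}$$

The bound follows from $|s|'\le-2\kappa|s|+|q|(1-|s|^2)$ and its analogue for $s_+$.

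**Lemma 2.** *(a) Suppose $q$ is supported in a bounded interval $I$. Let $\kappa>0$ and $\nu=\log|a(k+i\kappa)|$. Then*

$$\int_I|\Phi||\Psi|(z,k)\,dz\le4e^{\kappa|I|+\nu}\Big(|I|+\frac\nu{2\kappa}\Big).$$

*(b) Suppose $|a|\le M$ on $\mathbb R$, and let $J$ be an interval with $|J|\ge\|q\|_\infty$. Then $\int_J|\Psi(z,k)|^2dk\le CM^2|J|$ for every $z$.*

*Proof.* (a) Integrating $\det(\partial_\zeta\phi,\psi)'=-i(a+2\phi_2\psi_1)$ over $I$ gives $\partial_\zeta a=-2i\int_I\phi_2\psi_1$. Since $a=\phi_1\psi_2(1-ss_+)$,

$$\partial_\kappa\log|a|=\int_I\Big(\operatorname{Re}\frac{1+ss_+}{1-ss_+}-1\Big)dz\ge-|I|.$$

The functions $e^{i\zeta z}\phi_1(z)$ and $e^{-i\zeta z}\psi_2(z)$ are the coefficients $a$ of $q1_{(-\infty,z)}$ and $q1_{(z,\infty)}$. Applying the last inequality to both, we get for $z\in I$

$$|\phi_1\psi_2|(z,k)\le e^{\kappa|I|}|\phi_1\psi_2|(z,k+i\kappa)\le\frac{e^{\kappa|I|+\nu}}2\Big(\frac1{1-|s|^2}+\frac1{1-|s_+|^2}\Big).$$

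Integrate and use (3.4).

(b) The function $\operatorname{Re}\frac{1+ss_+}{1-ss_+}=\operatorname{Re}\frac{\phi_1\psi_2+\phi_2\psi_1}a$ is bounded and harmonic in $\zeta$. By (3.5) it is at most $5/3$ on the line $\kappa=|J|$. On the real axis it equals $(|\phi_1|^2+|\psi_1|^2)/|a|^2$, which is at least $|\Psi|^2/(4M^2)$. Apply the Poisson formula above the midpoint of $J$. ∎

## 4. The second energy

Put $V^\flat=\chi_{1/\hbar}*V$ and $V^\sharp=V-V^\flat$. Although $V$ is only in $H^1$, it obeys an $H^2$ bound up to a very small error.

**Proposition 3.** *For $t\ge t_0$ and $1\le\kappa\le\sqrt t$,*

$$A\lesssim t^{1/10},\qquad\|V^3\|_2+\|VV'\|_2\lesssim t^{1/4},\qquad\|V-\chi_\kappa*V\|_\infty\lesssim\kappa^{-3/2}t^{1/4},\tag{4.1}$$

$$\|V^\flat\|_{H^2}\lesssim t^{1/4},\qquad\|V^\sharp\|_2\lesssim t^{-3/4},\qquad\|(V^\sharp)'\|_2\lesssim t^{-1/4}.\tag{4.2}$$

*Proof.* **Step 1: an invariant of the cubic flow.** Let $s$ be the function in (3.5) for $q=V$ and $\zeta=i/(2\hbar)$. By Lemma 1, $|s|\le\hbar A\lesssim t^{-1/3}$. By the implicit function theorem applied to (3.5), $s\in H^2_y$ depends smoothly on $t$ and on $v\in H^1_y$. Define

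$$U=\frac{\bar s}{\hbar(1-|s|^2)},\qquad n=\frac{|s|^2}{\hbar^2(1-|s|^2)},\qquad\Theta=1+2\hbar^2n,\qquad Z=\frac{V-U}\hbar.$$

The definitions and (3.5) give

$$U'=\Theta Z,\qquad|U|^2=n+\hbar^2n^2,\qquad\Theta^2=1+4\hbar^2|U|^2,\qquad n'=2\operatorname{Re}(\bar UZ).$$

Consequently

$$|V|^2=|U|^2+\hbar n'+\hbar^2|Z|^2,\qquad|V'|^2=\Theta^2|Z|^2+\hbar\Theta(|Z|^2)'+\hbar^2|Z'|^2.$$

In $|V'|^2+|V|^4$, the terms with odd powers of $\hbar$ add up to $\hbar(\Theta|Z|^2)'+2\hbar|U|^2n'$, which is an exact derivative. Hence

$$\int(|V|^2-n)=\hbar^2\int(|Z|^2+n^2),\qquad\int(|V'|^2+|V|^4)=\int(|Z|^2+n^2)+\hbar^2\mathcal E,\tag{4.3}$$

where

$$\mathcal E=\int(|Z'|^2+\mathfrak p)\,dz,\qquad\mathfrak p=6|U|^2|Z|^2+4(\operatorname{Re}\bar UZ)^2+\hbar^2|Z|^4+2n^3+\hbar^2n^4.$$

By (3.4), $\int n=\hbar^{-1}\log|a(i/2\hbar)|$. So (4.3) expresses $\mathcal E$ through the mass, the cubic energy and $a$. For fixed $\hbar$ it is therefore invariant under the cubic flow of $V$.

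**Step 2: quantities controlled by $\mathcal E$.** Put

$$\Lambda^2=t^{1/2}+\mathcal E,\qquad\eta=\hbar A^2+t^{1-p/2}A^p\lesssim t^{-1/6}+t^{1-p/3}.$$

We have $|U|+\hbar|Z|\lesssim A$ and $n\asymp|U|^2$. Integrating by parts in $\int|Z|^4\le\operatorname{Re}\int U'\bar Z|Z|^2$ gives $\|Z\|_4^2\lesssim A\Lambda$. Using this, (4.3), Lemma 1 and $\hbar A\ll1$, we obtain

$$\|U\|_{H^2}+\|Z\|_{H^1}+\|UZ\|_2+\|U^3\|_2+\|V^3\|_2+\|VV'\|_2\lesssim\Lambda.\tag{4.4}$$

Let $F=-i\mathcal F(V)$ and $F_0=-i\mathcal F(U)$. By (2.2) and (4.4),

$$A^2\|F\|_2+A\|F'\|_2\lesssim\eta\Lambda,$$

$$\|F_0''\|_2+\hbar^{-1}\|(F-F_0)'\|_2\lesssim\eta\big(\|U''\|_2+\|Z'\|_2+A^{-1}\|Z\|_4^2\big)\lesssim\eta\Lambda.\tag{4.5}$$

**Step 3: almost monotonicity.** We differentiate $E=\hbar\mathcal E=\int(|Z'|^2+\mathfrak p)\,dy$ in time. By Step 1, the cubic vector field in (2.1) contributes nothing. We may therefore compute as if $\dot V=F$, with $\dot\hbar=-\hbar/2$.

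Write $\dot U=X$ and $\dot Z=-\frac12Z+Y$ for the resulting variations. Differentiating $V=U+\hbar Z$ and $U'=\Theta Z$ gives

$$X+\hbar Y=F+\hbar Z,\qquad X'=Y+e,\qquad e:=(\Theta-1)Y+\dot\Theta Z.$$

Thus

$$(1+\hbar\partial_z)X=F+\hbar Z+\hbar e,\qquad(1+\hbar\partial_z)Y=F'+\hbar Z'-e.\tag{4.6}$$

The operators $(1+\hbar\partial_z)^{-1}$ and $\hbar\partial_z(1+\hbar\partial_z)^{-1}$ have norm at most $1$ on $L^2$. Also $|\dot\Theta|\lesssim\hbar^2(|U||X|+|U|^2)$. Therefore

$$A^2\|X\|_2+A\|Y\|_2\lesssim\eta\Lambda+A\|e\|_2,\qquad\|e\|_2\lesssim\hbar\big(A^2\|X\|_2+A\|Y\|_2+\eta\Lambda\big).$$

Since $\hbar A\ll1$, it follows that

$$A^2\|X\|_2+A\|Y\|_2+\hbar^{-1}\|e\|_2\lesssim\eta\Lambda.\tag{4.7}$$

Split $F=F_0+(F-F_0)$ in the second equation of (4.6). Then (4.5) and (4.7) give

$$\|Y'\|_2\le\|Z'\|_2+C\eta\Lambda.$$

The coefficient of $\|Z'\|_2$ is exactly one. Since $(Z')^{\cdot}=-Z'+Y'$, we conclude that $\int(|Z'|^2)^{\cdot}\,dz\le C\eta\Lambda^2$.

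In $\dot{\mathfrak p}$, the contributions of $-Z/2$ and of the explicit factors $\hbar^2$ are nonpositive. Moreover $\Theta\dot n=2\operatorname{Re}(\bar UX)+\hbar^2n^2$. Hence

$$\dot{\mathfrak p}\le C\Big[(|U||Z|^2+|U|^5)|X|+(|U|^2|Z|+\hbar^2|Z|^3)|Y|+\hbar^2|U|^8\Big].$$

Its integral is at most $C(A^2\Lambda\|X\|_2+A\Lambda\|Y\|_2+\hbar^2A^2\Lambda^2)\le C\eta\Lambda^2$.

Altogether $\dot E\le C\eta(1+E)$. Because $p>3$, $\int^\infty\eta\,dt/t<\infty$. By (4.3), $E(t_0)\lesssim1$. So $E\lesssim1$ and $\Lambda\lesssim t^{1/4}$.

**Step 4: conclusion.** We have $\|U\|_\infty^5\lesssim\|U^3\|_2\|UU'\|_2\lesssim t^{1/2}$ and $\hbar\|Z\|_\infty\lesssim t^{-1/4}$. Hence $A\lesssim t^{1/10}$. The remaining claims follow from (4.4) and the usual mollifier estimates applied to $V=U+\hbar Z$. For example, since $\chi$ is even,

$$\|V-\chi_\kappa*V\|_\infty\lesssim\kappa^{-3/2}\|U''\|_2+\hbar\kappa^{-1/2}\|Z'\|_2.\qquad∎$$

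## 5. The nonlinear amplitude along a ray

For $P\in L^1\cap L^\infty$ and $c\in\mathbb R$, put $\theta=(z-c)^2/4$ and $\omega=\theta'=(z-c)/2$. Define $T_\pm$ and $\mathcal S$ by

$$T_\pm'=\mathsf N(e^{i\theta}P)T_\pm,\qquad T_\pm(\pm\infty)=\mathrm{Id},\qquad\mathcal S[P](c)=T_+^{-1}T_-.$$

This is the system of §3 for $q=e^{iz^2/4}P$ and $k=-c/4$, in a different gauge:

$$T_-=e^{i(kz+2k^2)\sigma_3}\Phi e^{-2ik^2\sigma_3},\qquad T_+=e^{i(kz+2k^2)\sigma_3}\Psi e^{-2ik^2\sigma_3}.$$

By definition,

$$\mathcal S[P(\cdot+\ell)](c)=\mathcal S[P](c+\ell).\tag{5.1}$$

By (3.2), the derivative of $\mathcal S[P](c)$ in the direction $f$ is

$$\mathcal D(f)=\int T_+^{-1}\mathsf N(e^{i\theta}f)T_-\,dz.$$

Our amplitude on the ray $x=ty$ is

$$\Gamma(t,y)=\mathcal S[V(t)](\sqrt t\,y).$$

By scaling, it equals $e^{2itk^2\sigma_3}Se^{-2itk^2\sigma_3}$, where $S$ is the scattering matrix of $u(t)$ at $k=-y/4$. So (3.3) becomes

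$$\dot\Gamma=\mathcal D(-i\mathcal F(V)).\tag{5.2}$$

In the rest of this section,

$$R=t^{1/6},\qquad I=[c-2R,c+2R],\qquad P=V^\flat+\vartheta V^\sharp\quad(0\le\vartheta\le1).$$

Proposition 3 gives

$$\|P\|_\infty\lesssim t^{1/10},\qquad\|P\|_2+\|P\,(V^\flat)'\|_2+\|V^\flat\|_{H^2}\lesssim R^{3/2}.\tag{5.3}$$

Put $M=M[P]=\sup_c|\mathcal S[P](c)|$ and $M_*=M(1+\log M)$. The constants in the next lemma do not depend on $M$.

**Lemma 4.** *Uniformly in $c$ and $\vartheta$,*

$$|T_+||T_-|\lesssim M\quad\text{for }|z-c|\ge R,\tag{5.4}$$

$$\int_I|T_+||T_-|\,dz\lesssim RM_*,\qquad\sup_z|T_+||T_-|\lesssim t^{1/10}RM_*.\tag{5.5}$$

*For $L\ge R$ and $f\in H^1\cap L^1$,*

$$\Big|\int_{|z-c|>L}T_+^{-1}\mathsf N(e^{i\theta}f)T_-\,dz\Big|\lesssim M\Big(\frac{\|f\|_\infty}L+\frac{\|f'\|_2+\|Pf\|_2}{L^{1/2}}\Big).\tag{5.6}$$

*Proof.* **The elliptic region.** Let $(f_1,f_2)^T\ne0$ be a vector solution of the system defining $T_\pm$. Put $e_0=|f_1|^2+|f_2|^2$ and $e_1=2e^{i\theta}\bar f_1f_2$. Then $|e_1|\le e_0$, and

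$$e_0'=2\operatorname{Re}(Pe_1),\qquad e_1'=i\omega e_1+2\bar Pe_0.$$

On $|z-c|\ge R$ make the normal form correction

$$\tilde e=e_0-2\operatorname{Re}(me_1),\qquad m=\frac P{i\omega}+\frac{(V^\flat)'}{\omega^2}.$$

By (5.3), $|m|\le1/4$ for large $t$, so $\tilde e\asymp e_0$. We compute

$$\tilde e'=2\operatorname{Re}\big((P-m'-i\omega m)e_1\big)-4e_0\operatorname{Re}(m\bar P).$$

Hence

$$|(\log\tilde e)'|\lesssim\frac{|(V^\sharp)'|}{|\omega|}+\frac{|P|+|(V^\flat)'|+|(V^\flat)''|+|P(V^\flat)'|}{\omega^2}.$$

By Cauchy–Schwarz, (4.2) and (5.3), the integral of the right side over $|z-c|\ge R$ is $O(1)$. Thus the propagator between any two points of the same half-line $\pm(z-c)\ge R$ is uniformly bounded. Since $T_-=T_+\mathcal S$, this proves (5.4).

**The resonant region.** Let $a_I$ be the coefficient $a$ of $q1_I$, and let $k=-c/4$. If $|c_1-c|\le R$, the complement of $I$ lies in the elliptic region for $c_1$. So $\mathcal S[P1_I](c_1)$ differs from $\mathcal S[P](c_1)$ by two bounded factors in $SU(1,1)$. Therefore

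$$|a_I(k_1)|\le CM\qquad\text{for }|k_1-k|\le R/4.$$

For all other real $k_1$, (3.1) gives $\log|a_I(k_1)|\le4R\|P\|_\infty$. Seen from $k+i/R$, these points have harmonic measure $O(R^{-2})$. The Poisson formula yields

$$\log|a_I(k+i/R)|\le\log(CM)+C\|P\|_\infty/R\le\log M+C.$$

On $I$, the matrices $T_\pm$ for $P$ and for $P1_I$ differ by bounded factors. Lemma 2(a) with $\kappa=1/R$ now gives the first bound in (5.5). The second follows from the first, from (5.4), and from $\big|(|T_+||T_-|)'\big|\le2|P||T_+||T_-|$.

For (5.6), write $e^{i\theta}=(i\omega)^{-1}(e^{i\theta})'$ and integrate by parts. A derivative falling on $T_+^{-1}$ or $T_-$ costs a factor $|P|$. Then use (5.4) and Cauchy–Schwarz. ∎

**Proposition 5.** *For $t\ge t_0$ and all $y,y_1$,*

$$|\Gamma|\lesssim1,\qquad|\dot\Gamma|\lesssim t^{7/6-p/2}A^{p+1},\tag{5.7}$$

$$|\Gamma(t,y)-\Gamma(t,y_1)|\lesssim t^{2/3}|y-y_1|+t^{-2/5}.\tag{5.8}$$

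*Proof.* **Boundedness.** Take $P=V$ and $f=-i\mathcal F(V)$. By (2.2) and (4.1),

$$\|f\|_\infty\lesssim t^{1-p/2}A^{p+1},\qquad\|f'\|_2+\|Vf\|_2\lesssim t^{1-p/2}A^{p-1}R^{3/2}.$$

In (5.2), use (5.5) on $I$ and (5.6) with $L=2R$ outside $I$. This gives

$$|\dot\Gamma|\lesssim M_*\,t^{7/6-p/2}A^{p+1}\lesssim M_*\,t^{-\beta_0},\qquad\beta_0:=\tfrac25\big(p-\tfrac{19}6\big)>0.$$

The continuous function $M(t)=M[V(t)]$ therefore satisfies

$$M(t)\le e^{\|u(t_0)\|_{L^1}}+C\int_{t_0}^tM(1+\log M)\,\tau^{-1-\beta_0}d\tau.$$

Let $\bar M(t)$ denote the right side. Then $\frac d{dt}\log(1+\log\bar M)\le Ct^{-1-\beta_0}$. So $M(t)\lesssim1$, and (5.7) follows.

**Removing $V^\sharp$.** We have $\partial_\vartheta\mathcal S[P]=\mathcal D(V^\sharp)$. Take $L=\sqrt t$. By (5.4) and (5.5), the $L^2$ norm of $|T_+||T_-|$ on $|z-c|\le L$ is at most

$$CM_*(t^{1/10}R^{3/2}+L^{1/2})\lesssim M_*t^{7/20}.$$

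By (4.2), this region contributes $O(M_*t^{-2/5})$ to $\mathcal D(V^\sharp)$. By (5.6), the rest contributes $O(Mt^{-1/2})$. The preceding Osgood argument, now in $\vartheta$ and starting from $\vartheta=1$, gives $M[P]\lesssim1$ for all $\vartheta$. Hence

$$|\mathcal S[V]-\mathcal S[V^\flat]|\lesssim t^{-2/5}.$$

**A Lipschitz bound.** Take $P=V^\flat$. Then $P'\in H^1\cap L^1$, and $\partial_c\mathcal S[P]=\mathcal D(P')$ by (5.1). By (5.3) and (5.6), the complement of $I$ contributes $O(R)$.

On $I$, put $\mathcal Y=\mathsf N(e^{i\theta}P)-\frac i2\omega\sigma_3$. Direct differentiation gives

$$(T_+^{-1}\mathcal YT_-)'=T_+^{-1}\big(\mathsf N(e^{i\theta}P')-\tfrac i4\sigma_3\big)T_-.$$

Since $|\mathcal Y|\lesssim R$ on $I$, (5.4) and (5.5) show that $I$ also contributes $O(R)$. Thus $|\partial_c\mathcal S[V^\flat]|\lesssim t^{1/6}$. As $c=\sqrt t\,y$, this proves (5.8). ∎

## 6. From the amplitude to the solution

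Define the oscillation of $V$ at unit scale by

$$\Omega(t)=\sup_{|\ell|\le1}\|V(\cdot+\ell)-V\|_\infty.$$

Fix $z_0$. Let $s$ be the function in (3.5) for $q=e^{iz^2/4}V$ and $\zeta=-z_0/4+i\kappa$, and put $\mathfrak s=e^{iz^2/4}s$. Then (3.5) becomes

$$\bar V=\mathfrak s'+\big(2\kappa-\tfrac i2(z-z_0)\big)\mathfrak s+V\mathfrak s^2.\tag{6.1}$$

**Lemma 6.** $A\lesssim1+\Omega$.

*Proof.* By (5.7) and the maximum principle, $|a(\zeta)|\lesssim1$. So (3.4) gives $\|s\|_2^2\le C/\kappa$. Test (6.1) against $\chi(z-z_0)$ and use $|s|<1$:

$$|\chi*V(z_0)|\le C(1+\kappa)+C\kappa^{-1}\|V\|_\infty.$$

Take $\kappa=2C$, and use $\|V-\chi*V\|_\infty\le\Omega$. ∎

**Lemma 7.** *Suppose $A\lesssim t^{1/10-d}$ for some $d\in[0,1/10]$. Put*

$$\beta=\min\{\beta_0+(p+1)d,\ 2/5\},\qquad\gamma=\frac{3\beta}{6\beta+4}.$$

*Then $\Omega(t)\lesssim t^{1/10-3\gamma/5}\log t$ for large $t$.*

*Proof.* **Step 1: the scattering data of translates are close.** By (5.7), $|\dot\Gamma|\lesssim t^{-\beta}$. Let $|y-y_1|\le t^{-1/2}$. Compare $\Gamma(t)$ with $\Gamma(\tau)$ at the earlier time $\tau=t^{3/(6\beta+4)}$, and apply (5.8) at time $\tau$:

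$$|\Gamma(t,y)-\Gamma(t,y_1)|\lesssim\tau^{-\beta}+\tau^{2/3}t^{-1/2}\lesssim t^{-\gamma}.$$

Fix $|\ell|\le1$ and let $\tilde V=V(\cdot+\ell)$. Tildes will denote the objects of §3 for $\tilde q=e^{iz^2/4}\tilde V$. By (5.1), and since $|a|\ge1$ and $|\tilde r|<1$,

$$\sup_k|r-\tilde r|\lesssim t^{-\gamma}.\tag{6.2}$$

**Step 2: $s$ and $\tilde s$ are close.** Take $\kappa=t^{1/10+2\gamma/5}$, so that $\|V\|_\infty\le\kappa\le\sqrt t$ for large $t$. For fixed $z$ define

$$\Xi_+(\zeta)=(\phi/a,\psi)\,(\tilde\phi/\tilde a,\tilde\psi)^{-1},\qquad\Xi_-(\zeta)=\sigma_1\overline{\Xi_+(\bar\zeta)}\sigma_1.$$

These matrices are analytic in the upper and lower half-planes respectively. They are continuous up to the real axis and tend to $\mathrm{Id}$ at infinity. On the real axis,

$$\Xi_+=\Psi\begin{pmatrix}1&0\\r-\tilde r&1\end{pmatrix}\tilde\Psi^{-1},\qquad\Xi_-=\Psi\begin{pmatrix}1&\overline{r-\tilde r}\\0&1\end{pmatrix}\tilde\Psi^{-1}.$$

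Cauchy's formula gives

$$|\Xi_+(\zeta)-\mathrm{Id}|\le\frac1{2\pi}\int\frac{|r-\tilde r|\,|\Psi||\tilde\Psi|}{|k-\zeta|}\,dk.$$

Cover $|k-\operatorname{Re}\zeta|\le t^6$ by consecutive intervals of length $\kappa$. By Lemma 2(b) and (5.7), the integral of $|\Psi||\tilde\Psi|$ over each is $O(\kappa)$. With (6.2), this region contributes $O(t^{-\gamma}\log t)$.

On the remaining region, use $|\Psi||\tilde\Psi|\lesssim t$, which follows from (5.5), and $\|r-\tilde r\|_{L^2}\lesssim t^{1/4}$, which follows from (3.1). By Cauchy–Schwarz this region contributes $O(t^{-7/4})$.

The matrix $\Xi_+$ maps $(1,\tilde s)^T$ to a multiple of $(1,s)^T$. Therefore, uniformly in $z$ and $z_0$,

$$|s-\tilde s|\le2|\Xi_+-\mathrm{Id}|\lesssim t^{-\gamma}\log t.$$

**Step 3: $V$ and $\tilde V$ are close.** Subtract the equations (6.1) for $V$ and $\tilde V$, and test against $\chi_\kappa(z-z_0)$. By (3.5), $|s|,|\tilde s|\le1/2$. Hence

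$$|\chi_\kappa*(V-\tilde V)(z_0)|\le C\kappa t^{-\gamma}\log t+\tfrac14\|V-\tilde V\|_\infty.$$

Take the supremum over $z_0$ and use (4.1):

$$\|V-\tilde V\|_\infty\lesssim\kappa t^{-\gamma}\log t+\kappa^{-3/2}t^{1/4}\lesssim t^{1/10-3\gamma/5}\log t.\qquad∎$$

**Proposition 8.** *There is $\delta\in(0,1/2)$ such that $A\lesssim1$ and $\Omega\lesssim t^{-\delta}$.*

*Proof.* By (4.1), the hypothesis of Lemma 7 holds with $d=0$. Suppose it holds for some $d$.

If $\beta>1/3$, then $\gamma>1/6$, and Lemmas 6 and 7 finish the proof.

If $\beta\le1/3$, then $\gamma\ge\beta/2$, so

$$\tfrac35\gamma\ge\tfrac3{10}\big(\beta_0+(p+1)d\big)>d+\tfrac14\beta_0.$$

Lemmas 6 and 7 then allow us to replace $d$ by $\min\{d+\beta_0/4,\,1/10\}$.

At $d=1/10$ we have $\beta_0+(p+1)d=p/2-7/6>1/3$. So the first case occurs after finitely many steps. ∎

This proves $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$.

## 7. The ODE along rays

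Let $w=\chi*V$. Then $\dot w=\chi*\dot V+\frac12(z\chi)'*V$, so (2.1) gives

$$i\dot w=2|w|^2w+\mathcal R,\tag{7.1}$$

$$\mathcal R=\big(\tfrac i2(z\chi)'-\chi''\big)*V+2\big(\chi*(|V|^2V)-|w|^2w\big)+\chi*\mathcal F(V).$$

The kernels $\chi'$, $\chi''$ and $(z\chi)'$ have mean zero, and $A\lesssim1$. Hence

$$|V-w|+|w'|+|w''|+|\mathcal R|\lesssim\sup_{|\ell|\le1}|V(z+\ell)-V(z)|+t^{1-p/2}\chi*|V|.\tag{7.2}$$

By Proposition 8, the right side is $O(t^{-\delta})$. This already implies modified scattering. The next lemma supplies the stated rates.

**Lemma 9.** $\|v_y\|_{L^2(dy)}\lesssim_\varepsilon t^\varepsilon$ *for every $\varepsilon>0$.*

*Proof.* In this proof, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and the real inner product of $L^2(dy)$. Put $\xi=v_y$, and write $\bar w\xi=\alpha_1+i\alpha_2$ with $\alpha_1,\alpha_2$ real. Differentiating (2.1) and using (7.2) gives

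$$i\dot\xi+\xi''=2|w|^2\xi+4w\alpha_1+O(t^{-\delta}|\xi|).$$

With (7.1), this implies $\dot\alpha_1=-\operatorname{Im}(\bar w\xi'')+O(t^{-\delta}|\xi|)$.

For a large constant $N$ define

$$\mathcal L=(N^2-\partial_z^2)^{-1},\qquad\mathcal K=(N^{-2}-\partial_z^2)\mathcal L=1-(N^2-N^{-2})\mathcal L,$$

$$Q=\langle\mathcal K\xi,\xi\rangle+4\langle\mathcal L\alpha_1,\alpha_1\rangle.$$

Then $Q\asymp_N\|\xi\|^2$, $\mathcal K\ge N^{-2}\mathcal L$, and $\dot{\mathcal L}=-\partial_z^2\mathcal L^2$.

The operators $\mathcal L$, $\mathcal L^{1/2}$ and $\partial_z\mathcal L$ are convolutions with real kernels having finite first moments. By (7.2), their commutators with $w$, $\bar w$ and $|w|^2$ have norm $O_N(t^{-\delta})$. Also $\bar w\xi''=(\bar w\xi)''-2(\bar w'\xi)'+\bar w''\xi$. So, up to errors $O_N(t^{-\delta}Q)$,

$$\langle\mathcal K\xi,\xi\rangle^{\cdot}=-(N^2-N^{-2})\|\partial_z\mathcal L\xi\|^2-8\langle\mathcal K\alpha_2,\alpha_1\rangle,$$

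$$4\langle\mathcal L\alpha_1,\alpha_1\rangle^{\cdot}=4\|\partial_z\mathcal L\alpha_1\|^2-8\langle\partial_z^2\mathcal L\alpha_2,\alpha_1\rangle.$$

Up to the same errors, $\|\partial_z\mathcal L\alpha_1\|^2\le\|w\|_\infty^2\|\partial_z\mathcal L\xi\|^2$. The two squared norms therefore have nonpositive sum when $N$ is large.

The other two terms add up to $-8N^{-2}\langle\mathcal L\alpha_2,\alpha_1\rangle$. Again up to the same errors, this is at most

$$8N^{-2}\|w\|_\infty\|\mathcal L^{1/2}\xi\|\,\|\mathcal L^{1/2}\alpha_1\|\le4N^{-1}\|w\|_\infty Q.$$

Thus $\dot Q\le(C/N+C_Nt^{-\delta})Q$, with $C$ independent of $N$. Choose $N$ large and apply Gronwall's inequality. ∎

**End of the proof of the theorem.** Since $\|(x+2it\partial_x)u\|_{L^2}=2\|v_y\|_{L^2(dy)}$, Lemma 9 gives the vector field bound.

The supremum in (7.2) is at most $\int_{z-1}^{z+1}|V'|$, and $p/2-1>1/2$. Hence $V-w$ and $\mathcal R$, as functions of $y$, are

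$$O(t^{-1/4+\varepsilon})\text{ in }L^\infty(dy)\qquad\text{and}\qquad O(t^{-1/2+\varepsilon})\text{ in }L^2(dy).\tag{7.3}$$

Fix $y$. By (7.1), $\big|(|w|^2)^{\cdot}\big|\lesssim|\mathcal R|$. So $|w|^2$ has a limit $\rho_\infty(y)$, and $|w|^2-\rho_\infty$ obeys (7.3). Next,

$$\big|(we^{2i\rho_\infty\log t})^{\cdot}\big|\lesssim|\mathcal R|+\big||w|^2-\rho_\infty\big|.$$

Thus $we^{2i\rho_\infty\log t}$ converges at the rates (7.3) to a function $W$ with $|W|^2=\rho_\infty$. Returning to $u$ gives the asymptotic formula and both remainder bounds. Conservation of mass gives $\|W\|_{L^2}=\|u_0\|_{L^2}$.

Finally, let $W_t=we^{2i|w|^2\log t}$. Then $\|W_t\|_{H^1(dy)}\lesssim t^{2\varepsilon}$ and $\|W_t-W\|_{L^2(dy)}\lesssim t^{-1/2+2\varepsilon}$. Given $\sigma<1$, take $\varepsilon$ small and interpolate these bounds for $W_{2t}-W_t$. Summing over dyadic $t$ shows that $W\in H^\sigma$. ∎
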